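\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\ut}{\tilde u}
\newcommand{\LL}{\mathcal L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1:} }
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sech}{sech}

\title{Uniform Stability of KdV--Burgers Shocks for Arbitrary Dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every viscous-dispersive shock of the Korteweg--de Vries--Burgers equation is stable, however strongly it oscillates. This was known only for relative dispersion $\kappa\le3.9$, and on most of that range only with computer assistance. We first establish spectral stability for all $\kappa>0$ by an analytic argument. We then obtain an $L^2$ estimate up to a shift, together with time-asymptotic stability, for perturbations of small amplitude and arbitrarily large $L^2$ norm. The estimate is uniform in the zero viscosity-dispersion limit.
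\end{abstract}

\section{Introduction}
This paper concerns the Korteweg--de Vries--Burgers (KdVB) equation
\begin{equation}\label{kdvb}
u_t+uu_x=\e u_{xx}-\delta u_{xxx},\qquad u(0,x)=u_0(x),\qquad t>0,\ x\in\R,
\end{equation}
with viscosity $\e>0$ and dispersion $\delta>0$. It is a basic model for undular bores and weak plasma shocks. For end states $u_->u_+$ we write
\[
\sigma=\frac{u_-+u_+}2,\qquad s=\frac{u_--u_+}2,\qquad l=\sqrt{\frac\delta s},\qquad \kappa=\frac{\delta s}{\e^2}.
\]
Bona--Schonbek \cite{BS} showed that there is a traveling wave $\ut(x-\sigma t)$ with $\ut(\pm\infty)=u_\pm$, unique up to translation. It is monotone for $\kappa\le\frac14$ and has infinitely many oscillations for $\kappa>\frac14$. For large $\kappa$ it resembles a long train of KdV solitary waves.

The computations of Canosa--Gazdag \cite{CG} suggest that all these shocks are stable. Pego \cite{Pego} proved stability in the monotone case, and Naumkin--Shishmarev \cite{NS} treated nearly monotone profiles. Howard--Zumbrun \cite{HZ} reduced stability under small localized perturbations to a spectral condition.

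More recent results rest on $L^2$-contraction up to a shift, as in Kang--Vasseur \cite{KV}, and allow arbitrarily large perturbations. Barker--Bronski--Hur--Yang \cite{BBHY} proved contraction when an associated Schr\"odinger operator has exactly one bound state. They verified this analytically for $\kappa\le\frac14$ and by validated numerics for $0.2533\le\kappa\le3.9$. Chen--Eun--Kang--Shen \cite{CEKS} gave an analytic proof for $\frac14<\kappa<\frac12$ and applied it to zero viscosity-dispersion limits. Decay rates \cite{SS} and a two-dimensional extension \cite{BCH} were obtained under the same bound state condition.

Altogether, stability is known for $\kappa\le3.9$; see the account in \cite{BCH}. Numerically, a second bound state appears at $\kappa\approx4.1$. Even spectral stability beyond this value, and in particular as $\kappa\to\infty$, is left as a question in \cite{BBHY}. Here we remove the restriction on $\kappa$. No step of the proof uses a computer.

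\subsection{Main Results}
We use the global existence result of \cite[Appendix A]{CEKS}. If $u_0-\ut\in H^1(\R)$, then \eqref{kdvb} has a unique solution with $u-\ut\in C([0,T];H^1)\cap L^2(0,T;H^2)$ for all $T$. The same holds with $\ut$ replaced by $0$.

\begin{theorem}\label{thm:main}
For every $\kappa>0$ and $M>0$ there exist $\alpha_0>0$ and $C>0$, depending only on $\kappa$ and $M$, with the following property. Let $\delta s/\e^2=\kappa$, and let $w_0=u_0-\ut\in H^1(\R)$ satisfy
\begin{equation}\label{small}
\sup_{y\in\R}\ \frac1l\int_y^{y+l}w_0^2\,dx\le\alpha_0^2s^2 .
\end{equation}
Define the perturbation $w$ and the shift $X$ by
\begin{equation}\label{shift}
w(t,x)=u(t,x+\sigma t+X(t))-\ut(x),\qquad \dot X=-\frac Ms\int_\R w\,\ut'\,dx,\qquad X(0)=0 .
\end{equation}
Then
\begin{equation}\label{est}
\sup_{t\ge0}\|w(t)\|_{L^2}^2+s\int_0^\infty|\dot X|^2dt+\e\int_0^\infty\|w_x\|_{L^2}^2dt\le C\|w_0\|_{L^2}^2 .
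\end{equation}
Moreover, as $t\to\infty$,
\begin{equation}\label{decay}
\|w(t)\|_{L^q}\to0\quad\text{for all }2\le q\le\infty,\qquad \dot X(t)\to0 .
\end{equation}
\end{theorem}

\begin{remark}
(1) Condition \eqref{small} holds if $\|w_0\|_{L^\infty}\le\alpha_0s$, and also if $\|w_0\|_{L^2}\le\alpha_0s\sqrt l$. It imposes no bound on the $L^2$ or $H^1$ norm of $w_0$, and no rate of decay in $x$.

(2) Theorem \ref{thm:main} extends the estimate of \cite[Theorem 1.1]{CEKS}, up to a constant factor, from $\frac14<\kappa<\frac12$ to all $\kappa$. The factor is unavoidable: we show in Section \ref{sec:idea2} that contraction is false for large $\kappa$.

(3) For $\kappa\le3.9$, the results of \cite{BBHY,CEKS} need no condition like \eqref{small}, so they are not contained in ours. We do not decide whether perturbations of large amplitude are attracted to the shock when $\kappa>3.9$.
\end{remark}

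\begin{remark}\label{rmk:norm}
The substitution $u=\sigma+s\,\hat u(st/l,(x-\sigma t)/l)$ preserves the form of \eqref{small}--\eqref{decay}. In Sections 2--4 we may therefore assume
\[
u_\pm=\mp1,\qquad\delta=1,\qquad\e=\kappa^{-1/2}.
\]
Then \eqref{small} reads $\|w_0\|_\ul\le\alpha_0$, where $\|h\|_\ul=\sup_y\|h\|_{L^2(y,y+1)}$.
\end{remark}

Since only the amplitude is restricted, Theorem \ref{thm:main} applies to data that stay fixed while viscosity and dispersion vanish. This gives a counterpart of the limit theorem of \cite{CEKS} for every $\kappa$. Let $\bar u(x)=u_\pm$ for $\pm x>0$ be the Riemann shock.

\begin{theorem}\label{thm:limit}
Fix $\e,\delta>0$ and $u_->u_+$. Suppose that $\|u^0-\bar u\|_{L^\infty}\le\alpha_0s$ and $\mathcal E_0=\|u^0-\bar u\|_{L^2}^2<\infty$. Let $u^\nu$ solve \eqref{kdvb} with coefficients $(\nu\e,\nu^2\delta)$ and data $\ut(\cdot/\nu)+\phi_\nu*(u^0-\bar u)$, where $\phi_\nu\ge0$ is a standard mollifier. Then there are shifts $X_\nu$ such that, for all $t,\nu>0$,
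\begin{equation}\label{limit}
\|u^\nu(t)-\bar u(\cdot-\sigma t-X_\nu(t))\|_{L^2}\le\sqrt{C\mathcal E_0}+\sqrt\nu\,\|\ut-\bar u\|_{L^2}.
\end{equation}
Along a sequence $\nu\to0$, we have $u^\nu\rightharpoonup u_\infty$ in $L^2_{loc}([0,\infty)\times\R)$ and $X_\nu\to X_\infty$ locally uniformly. For a.e.\ $t$,
\[
\|u_\infty(t)-\bar u(\cdot-\sigma t-X_\infty(t))\|_{L^2}^2\le C\mathcal E_0,\qquad s\,|X_\infty(t)|^2\le Ct\,\mathcal E_0 .
\]
\end{theorem}

Section 2 describes the profile, states our third result, on spectral stability, and outlines the arguments. That result is proved in Section 3. Theorems \ref{thm:main} and \ref{thm:limit} are proved in Sections 4 and 5.

\section{Properties of the Shock and Main Ideas}
\subsection{Structure and Spectrum of Viscous-Dispersive Shocks}
With the normalization of Remark \ref{rmk:norm}, put
\[
v=\ut-1,\qquad U=\ut+1,\qquad p=\ut',\qquad f=\tfrac12(1-\ut^2)=-\tfrac12vU .
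\]
The profile equation is $p'=\e p+f$, and $f'=-\ut p$. We recall the following from \cite{BS}. The profile satisfies $-1<\ut<2$. Its orbit in the $(\ut,p)$-plane runs from the source $(1,0)$ to the saddle $(-1,0)$, with exponential convergence at both ends. If $\e<2$, there is a last critical point $x_0$, with $v_0:=v(x_0)>0$ and $p<0$ on $(x_0,\infty)$. If $\e\ge2$, then $p<0$ on $\R$ and we set $x_0=-\infty$.

We use three energies,
\[
E_k=3p^{2-k}(p-\e v)^k+v^2(3+v),\qquad k=0,1,2 .
\]
All vanish at $-\infty$. Since $(p-\e v)'=f$ and $(v^2(3+v))'=-6fp$,
\begin{equation}\label{E}
E_0'=6\e p^2,\qquad E_1'=\e\big(E_1+\tfrac12v^3\big),\qquad E_2'=3\e v^2U .
\end{equation}
In particular $E_0\le E_0(+\infty)=4$, so $|p|\le2/\sqrt3$. Next let
\begin{equation}\label{m}
m=-\frac pU,\qquad\text{so that}\quad m'=m^2+\e m+\frac v2,\qquad W:=m^2+2m'=3m^2+2\e m+v .
\end{equation}
At the saddle, $m$ tends to the positive root $\mu$ of $\mu^2+\e\mu=1$.

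\begin{lemma}\label{lem:profile}
On $(x_0,\infty)$ we have
\[
0<m<\mu,\qquad 0<m'<\frac U6,\qquad W>G(m):=\frac{m(2-\e m)}{2m+\e},\qquad W'>0 .
\]
In particular, if $\e<2$, then $v_0<W<\mu^2$ there.
\end{lemma}

\begin{proof}
Suppose that $h(+\infty)=0$ and $h'<(2m+\e)h$ on $(x_0,\infty)$. Then $h>0$, because $m>0$ and so $h$ would keep decreasing once it is nonpositive. From \eqref{m} we compute
\begin{gather*}
m''=(2m+\e)m'-\tfrac12mU,\qquad
\big(\tfrac16U-m'\big)'=(2m+\e)\big(\tfrac16U-m'\big)-\tfrac16\e U,\\
W'=(2m+\e)\big(W-G(m)\big).
\end{gather*}
The first two identities give $0<m'<U/6$, and hence $m<\mu$. Therefore $G'(m)=2\e(1-m^2-\e m)/(2m+\e)^2>0$. Since $G(\mu)=\mu^2=W(+\infty)$, the same principle applies to $h=W-G(m)$. Finally, $W(x_0)=v_0$.
\end{proof}

The linearization of \eqref{kdvb} at the shock is
\[
\LL w=-w'''+\e w''-(\ut w)' .
\]
For $b>0$, let $H^k_b$ be the space with norm $\|(\cosh bx)^{1/2}w\|_{H^k}$, and let $L^2_b=H^0_b$.

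\begin{theorem}\label{thm:spec}
Let $\e>0$ be arbitrary. The spectrum of $\LL$ on $L^2(\R)$ lies in $\{\re\lambda<0\}\cup\{0\}$. For all small $b>0$, the spectrum of $\LL$ on $L^2_b$ consists of the algebraically simple eigenvalue $0$, with eigenfunction $\ut'$, and a subset of $\{\re\lambda\le-\gamma\}$ for some $\gamma>0$.
\end{theorem}

\subsection{Idea for the Proof of Theorem \ref{thm:spec}}
Monotone shocks are stable. By continuation in $\e$, it is therefore enough to exclude nonzero eigenvalues on the imaginary axis. For this we need no positive energy. It suffices to find a quadratic expression in the eigenfunction that is monotone in $x$, since any such expression vanishes at both ends.

We construct two expressions, $\Phi$ and $Q$, for the \emph{adjoint} equation. Both are first integrals when $\e=0$. They were suggested by the higher KdV conservation laws, which also underlie the stability of periodic KdV waves \cite{ND}.

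The expression $\Phi$ leads to the operator $-3\partial_x^2+W$, after a Darboux-type substitution comparable to the use of the Miura map in \cite{MV}. This settles $\e\ge\frac12$. The derivative of $Q$ has a single term of indefinite sign. For $\e\le\frac12$ we absorb it using a weight that follows the amplitude of the oscillations. The identities \eqref{E} bound this weight without any count of the oscillations, which is why the argument works as $\e\to0$.

\subsection{Idea for the Proof of Theorem \ref{thm:main}}\label{sec:idea2}
For any Lipschitz shift, the perturbation satisfies the identity used in \cite{BBHY,CEKS},
\begin{equation}\label{L2}
\frac12\frac d{dt}\int w^2=\dot X\int wp-\e\int w_x^2-\frac12\int pw^2 .
\end{equation}
It cannot give contraction when $\e\le10^{-3}$. Indeed, on $J=\{x>x_0:\frac12\le U\le1\}$ we have $\frac12<m<1$ (see the proof of Lemma \ref{lem:tail}). Thus $p\le-\frac14$ on $J$, and $|J|\ge\log2$. Some combination $w_0\ne0$ of the first two Dirichlet modes of $J$ satisfies $\int w_0p=0$ and $\|w_0'\|_{L^2}^2\le83\|w_0\|^2_{L^2}$. For every nonzero multiple of $w_0$ and every Lipschitz shift with $X(0)=0$, the right side of \eqref{L2} is then positive for small $t$.

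We argue instead as follows. Let $g$ be the KdVB solution with data $w_0$ and no shock. Far from the shock, $w$ should be close to a Galilean translate of $g$. The difference is driven by localized terms, so we can estimate it with exponential weights, as in Sattinger \cite{Sat}, where Theorem \ref{thm:spec} gives a spectral gap. This requires $g$ to keep a small amplitude for all time, although \eqref{kdvb} has no maximum principle. We prove a substitute by the nonlinear adjoint method of Evans \cite{Evans}.

\section{Proof of Theorem \ref{thm:spec}: Spectral Stability}
The main step is the following.

\begin{proposition}\label{prop:imag}
Let $\e>0$ and $\lambda\in i\R\setminus\{0\}$. If $y\in H^3(\R;\mathbb C)$ solves
\begin{equation}\label{adj}
y'''+\e y''+\ut y'=\lambda y,
\end{equation}
then $y\equiv0$.
\end{proposition}

\subsection{Two Key Identities}
Let $y$ be as in the proposition. Then $y$ and all its derivatives lie in $L^2$ and vanish at $\pm\infty$. For complex numbers write $\ip ab=\re(a\bar b)$. Multiplication by $\lambda$ or $1/\lambda$ is skew for this product. Define
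\[
\eta=\frac{fy'-py''}\lambda,\quad j=-\frac\eta U-y,\quad z=\eta+vy,\quad I=-\ip{y'}{y''/\lambda},\quad P=I+\frac12|y|^2 .
\]
From \eqref{adj} and the profile equation,
\begin{gather}
\eta'=-py,\qquad j'=mj-y',\qquad z'=vy',\qquad P'=-\e I,\label{rel1}\\
pI=\ip{y'}\eta,\qquad fI=\ip{y''}\eta,\qquad mI=\ip{y'}{y+j}.\label{rel2}
\end{gather}

\begin{lemma}\label{lem:id1}
We have $\displaystyle\int_\R\big(3|j'|^2+W|j|^2\big)dx=0$.
\end{lemma}

\begin{proof}
Let $H=\ip y{y''+\e y'}-\frac12|y'|^2+\frac12\ut|y|^2$. By \eqref{m} and \eqref{adj}--\eqref{rel2},
\begin{gather*}
H'=\e|y'|^2+\tfrac12p|y|^2,\qquad \ip y\eta'=pI-p|y|^2,\\
\big((v+2\e m)P\big)'=(p+2\e m^2)I+\big(\tfrac12p+\e m'\big)|y|^2 .
\end{gather*}
Hence $\Phi=3H+\ip y\eta-(v+2\e m)P+\e m|y|^2$ satisfies
\[
\Phi'/\e=3|y'|^2-2m\ip{y'}j=3|j'|^2+m^2|j|^2-2m(|j|^2)',
\]
where we used $y'=mj-j'$. Now integrate over $\R$.
\end{proof}

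For the second identity, put $n=9-2\e^2$ and
\begin{align*}
R&=\ip y{vy''+(\e v-p)y'}-\tfrac12v|y'|^2,&
S&=\ip y{py''-fy'}-\tfrac12p|y'|^2,\\
\Theta&=\tfrac12|y''|^2+\tfrac12\ut|y'|^2-\ip{\lambda y}{y'},&
Q&=\tfrac12\big(|z|^2-v^2I\big)+3R-2\e S+n\Theta .
\end{align*}

\begin{lemma}\label{lem:id2}
We have $-Q'/\e=n|y''|^2+\frac32v^2|y'|^2-\frac12v^2I$.
\end{lemma}

\begin{proof}
Using \eqref{adj}--\eqref{rel2} and $\ut v+f=\frac12v^2$, we find
\begin{align*}
\big(|z|^2-v^2I\big)'&=3v^2\ip y{y'}+\e v^2I,&
R'&=\big(\e v-\tfrac32p\big)|y'|^2-\tfrac12v^2\ip y{y'},\\
S'&=-\tfrac12(3f+\e p)|y'|^2,&
\Theta'&=-\e|y''|^2+\tfrac12p|y'|^2 .
\end{align*}
In $Q'$ the terms $v^2\ip y{y'}$ and $p|y'|^2$ cancel, and $v+f=-\frac12v^2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:imag} for $\e\ge\frac12$}
It suffices to show that $j=0$ on a half-line. Then $y'=0$ and $y=0$ there, so $y\equiv0$. If $\e\ge2$, then $W>0$ on $\R$ by Lemma \ref{lem:profile}, and Lemma \ref{lem:id1} gives $j\equiv0$.

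Let $\frac12\le\e<2$. We use an estimate of Bargmann type, as \cite{BBHY} does for a different operator. By Lemma \ref{lem:profile}, $v_0<\mu^2<0.61$. Hence $e_0:=E_0(x_0)=v_0^2(3+v_0)$ satisfies $e_0<1.35$ and $e_0<\sqrt{3v_0}$. On $(-\infty,x_0]$ we have $v^2(3+v)\le e_0$, so
\begin{equation}\label{Ubound}
1.2\le U\le2.61 .
\end{equation}
On $(x_0,\infty)$, the bound $W\ge v_0$ gives $3|j'|^2+W|j|^2\ge-\sqrt{3v_0}\,(|j|^2)'$. On $(-\infty,x_0)$, put $\psi=U^{2/3}j$, so that $\psi'=U^{2/3}(j'-\frac23mj)$. Since $m(x_0)=0$, Lemma \ref{lem:id1} and an integration by parts yield
\[
\sqrt{3v_0}\,|j(x_0)|^2+3\int_{-\infty}^{x_0}U^{-4/3}|\psi'|^2\le\frac13\int_{-\infty}^{x_0}U^{-10/3}p^2|\psi|^2 .
\]
Let $\mathcal N=\sqrt{3v_0}\,|\psi(x_0)|^2+3\int_{-\infty}^{x_0}|\psi'|^2$. By the Cauchy--Schwarz inequality,
\[
|\psi(x)|^2\le\mathcal N\Big(\frac1{\sqrt{3v_0}}+\frac{x_0-x}3\Big),\qquad x\le x_0 .
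\]
Using \eqref{Ubound}, $2.61^{4/3}<2\cdot1.2^{10/3}$ and $p^2=E_0'/(6\e)$, we obtain
\begin{equation}\label{barg}
\mathcal N\le\frac23\int_{-\infty}^{x_0}p^2|\psi|^2\le\frac{\mathcal N}{9\e}\Big(1+\frac13\int_{-\infty}^{x_0}E_0\Big).
\end{equation}
By \eqref{Ubound}, $\frac12v^3\ge-\frac2{11}E_0$ on $(-\infty,x_0]$. Since $E_1=E_0-3\e vp$, integrating the second identity in \eqref{E} gives
\[
\frac9{11}\int_{-\infty}^{x_0}E_0\le\int_{-\infty}^{x_0}\Big(E_0+\frac{v^3}2\Big)=\frac{e_0}\e+\frac32\e v_0^2\le\frac{1.35}\e+0.56\,\e .
\]
The coefficient of $\mathcal N$ on the right of \eqref{barg} is thus at most $\frac1{9\e}+\frac{11}{243}(1.35\e^{-2}+0.56)<\frac12$. Hence $\mathcal N=0$, and $j=0$ on $(-\infty,x_0)$. \qed

\subsection{Proof of Proposition \ref{prop:imag} for $\e\le\frac12$}
In this subsection $0<\e\le\frac12$, so $8.5\le n\le9$. We first choose a point $x_*$ that separates the oscillations from the right tail.

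\begin{lemma}\label{lem:tail}
There is $x_*>x_0$ with $p(x_*)=\e v(x_*)$ and $a_*:=-v(x_*)\in(1,2)$. Moreover,
\begin{equation}\label{tail}
3m^2|v|-\tfrac12v^2\ge\tfrac1{16}a_*^2(6a_*+1)\qquad\text{on }[x_*,\infty).
\end{equation}
\end{lemma}

\begin{proof}
The inequality $W>G(m)$ on $(x_0,\infty)$ reads
\begin{equation}\label{vm}
-v<m\Big(3m+2\e-\frac{2-\e m}{2m+\e}\Big).
\end{equation}
The bracket increases with both $m$ and $\e$, so the right side is at most $\frac23$ if $m\le\frac12$. Thus $m>\frac12$ at the point of $(x_0,\infty)$ where $v=-1$, and there $p-\e v=\e-m<0$. As $p-\e v\to2\e$ at $+\infty$, there is a later zero $x_*$.

For $x\ge x_*$ we have $\e=m(x_*)(2-a_*)/a_*\le m(2-a_*)/a_*$. Inserting this bound in \eqref{vm} gives
\[
|v|\le\frac{8(1+a_*)}{a_*(2+a_*)}m^2-\frac{2a_*}{2+a_*},
\]
and therefore
\[
m^2\ge\frac{a_*}8\Big(|v|+\frac{|v|+2a_*}{1+a_*}\Big)\ge\frac{a_*}8\Big(|v|+\frac32\Big).
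\]
So the left side of \eqref{tail} is at least $\frac9{16}a_*|v|+\frac18(3a_*-4)v^2$. This increases with $|v|\in[a_*,2]$, and at $|v|=a_*$ it equals the right side.
\end{proof}

Next we construct the weight. Write $v^\pm=\max(\pm v,0)$ and $\rho=v^2/50$.

\begin{lemma}\label{lem:weight}
The linear problem
\begin{equation}\label{c}
\frac{c'}\e=\rho c+\frac{(c+\frac12)(v^-)^3+\rho v^2}{2E_1},\qquad c(-\infty)=\frac1{50},
\end{equation}
has a nondecreasing solution on $(-\infty,x_*]$, and $c(x_*)\le\dfrac{6a_*+1}{16(3-a_*)}<1$.
\end{lemma}

\begin{proof}
On this interval $E_2$ increases from $0$ to $a_*^2(3-a_*)$. Define $a(x)\in(0,a_*]$ by $a^2(3-a)=E_2$. Since $v^2(3-|v|)\le E_2$, we have $|v|\le a$, and so $U\ge2-a$. By \eqref{E}, $a(2-a)a'=\e v^2U$. Hence
\begin{equation}\label{aa}
\e v^2\le aa' .
\end{equation}
Also $E_1=E_2+3\e v(p-\e v)\ge E_2-\frac94(p-\e v)^2-\frac14v^2$. As $3+v\ge1$, this gives
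\begin{equation}\label{E1}
E_1\ge\tfrac14E_2+\tfrac12v^2(3+v)\ge(3-a)\big(\tfrac14a^2+\tfrac12v^2\big)\ge\frac{(3-a)a|v|}{\sqrt2}.
\end{equation}
Thus $E_1>0$, and the coefficients of \eqref{c} are nonnegative and integrable at $-\infty$. So $c$ exists and is nondecreasing. By \eqref{aa} and \eqref{E1},
\[
\frac{c'}{c+\frac12}\le\frac{\e v^2}{50}+\frac{\e|v|^3}{2E_1}\Big(1+\frac{|v|}{25}\Big)\le\Big(\frac1{\sqrt2\,(3-a)}+\frac a{20}\Big)a' .
\]
Integrating, we get $c+\frac12\le\frac{25}{48}(1-a/3)^{-0.71}e^{a^2/40}$. For $0\le a\le2$, the series of the logarithm shows that
\begin{align*}
-0.29\log(1-a/3)&\ge0.096a+0.016a^2+0.003a^3\\
&\ge0.08a+0.029a^2\ \ge\ a^2/40-\log(1-0.08a).
\end{align*}
The middle step is $16-13a+3a^2>0$. Therefore
\[
c+\frac12\le\frac{25}{48}\cdot\frac{1-0.08a}{1-a/3}=\frac12+\frac{6a+1}{16(3-a)}.\qedhere
\]
\end{proof}

We now prove the proposition. Suppose that $y\not\equiv0$. Put $\chi=cE_1$ on $(-\infty,x_*]$, extend $\chi$ by the constant $\chi(x_*)$, and let
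\[
\Psi=\chi P-Q .
\]
This function is continuous and vanishes at $\pm\infty$.

\step{1} We bound $\lambda$. Integrating Lemma \ref{lem:id2} and using $|v|\le2$,
\begin{align*}
0<\int\Big(n|y''|^2+\frac32v^2|y'|^2\Big)=\frac12\int v^2I&\le\frac1{|\lambda|}\int|v||y'||y''|\\
&\le\frac1{|\lambda|\sqrt{6n}}\int\Big(n|y''|^2+\frac32v^2|y'|^2\Big).
\end{align*}
Hence $n|\lambda|\le\sqrt{n/6}\le\sqrt{3/2}$.

\step{2} We show that $\mathcal D:=\Psi'/\e-\rho\Psi\ge0$ on $(-\infty,x_*)$. By \eqref{E} and \eqref{c},
\[
\theta:=\chi'/\e-\rho\chi=cE_1+\tfrac c2(v^+)^3+\tfrac14(v^-)^3+\tfrac12\rho v^2 .
\]
By Lemma \ref{lem:id2} and $P'=-\e I$,
\[
\mathcal D=n|y''|^2+\tfrac32v^2|y'|^2+\tfrac12\theta|y|^2+\rho\big(Q+\tfrac12v^2I\big)+\Big(\tfrac c2(v^+)^3+\tfrac14(v^-)^3-\tfrac12v^2\Big)I .
\]
The last bracket equals $\beta vf$, where $\beta=\frac12$ for $v\le0$ and $\beta=(1-cv)/U\in(0,\frac12)$ for $v>0$. By \eqref{rel2}, $\beta vfI=\beta v\ip{y''}{z-vy}$. Furthermore,
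\begin{align*}
Q+\tfrac12v^2I={}&\tfrac12|z|^2+\tfrac n2|y''|^2+\big(\tfrac n2\ut-\tfrac32v+\e p\big)|y'|^2+(3v-2\e p)\ip y{y''}\\
&+\big(\e(v-v^2)-3p\big)\ip y{y'}-n\ip{\lambda y}{y'} .
\end{align*}
Recall that $-2<v<1$ and $|p|\le2/\sqrt3$. The coefficient of $|y'|^2$ in this formula is at least $-2.1$. By Step 1, the last two terms together are at most $(3+2\sqrt3+\sqrt{3/2})|y||y'|\le7.7|y||y'|$ in absolute value. With $d=|\beta-(3v-2\e p)/50|$, it follows that
\begin{align*}
\mathcal D\ge{}&8.5|y''|^2+1.4v^2|y'|^2+0.01v^2|z|^2+\tfrac12\theta|y|^2\\
&-\tfrac12|v||z||y''|-d\,v^2|y||y''|-0.154\,v^2|y||y'| .
\end{align*}
The three cross terms are bounded, respectively, by
\[
0.01v^2|z|^2+6.25|y''|^2,\qquad 2.25|y''|^2+\tfrac19d^2v^4|y|^2,\qquad 1.4v^2|y'|^2+0.005v^2|y|^2 .
\]
Also $c\ge\frac1{50}$ and $E_1\ge v^2(3+v)-\frac34\e^2v^2\ge v^2(2.8+v)$. Thus
\[
\mathcal D\ge\Big(0.023+0.01v+\tfrac18v^--\tfrac19d^2v^2\Big)v^2|y|^2 .
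\]
For $0\le v<1$ we have $d\le0.524$, so $\frac19d^2v^2\le0.031v\le0.023+0.01v$. For $-2<v<0$ we have $d\le0.65$, so $\frac19d^2v^2\le\frac18|v|$, while $0.023+0.01v>0$. Hence $\mathcal D\ge0$. Since $\rho$ is integrable at $-\infty$ and $\Psi(-\infty)=0$, we conclude that $\Psi(x_*)\ge0$.

\step{3} We treat $[x_*,\infty)$, where $U<1$ and $|v|=2-U$. Put $\zeta=\chi(x_*)+\frac12v^2$ and $\Gamma=\zeta/m$. Since $E_1(x_*)=a_*^2(3-a_*)$, Lemmas \ref{lem:tail} and \ref{lem:weight} give
\begin{equation}\label{zeta}
0<\zeta\le3m^2|v| .
\end{equation}
As $\zeta'=|v|mU$ and $m'<U/6$, we get $m^2\Gamma'\ge U(m^2|v|-\zeta/6)\ge0$. Consider
\[
Z=\Psi/\e+\tfrac12\Gamma\big(|y|^2+(1-U)|j|^2\big).
\]
By \eqref{rel2}, $\zeta I=\Gamma\ip{y'}{y+j}$. Lemma \ref{lem:id2} and \eqref{rel1} then yield
\[
Z'\ge n|y''|^2+\tfrac32v^2|y'|^2-\Gamma|v|\ip{y'}j+\tfrac12\zeta|v||j|^2\ge n|y''|^2 ,
\]
because $\Gamma^2\le3\zeta|v|$ by \eqref{zeta}. But $Z(x_*)\ge0$ by Step 2, and $Z(+\infty)=0$. So $y''=0$ on $(x_*,\infty)$. This forces $y\equiv0$, a contradiction. \qed

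\subsection{Proof of Theorem \ref{thm:spec}}\label{sec:cont}
Let $\e$ range over a compact interval in $(0,\infty)$ containing $2$. The profile is a branch of the stable manifold of a hyperbolic saddle, and it emanates from a source. We can therefore choose its translate to depend continuously on $\e$ in $W^{1,\infty}$, with uniform exponential convergence at $\pm\infty$. All constants below are uniform on this interval, and $b>0$ is any sufficiently small number.

\step{1} Let $\Sigma=\{\re\lambda\ge0\}\setminus\{0\}$. The limiting symbols $ik^3-\e k^2\pm ik$, $k\in\R$, do not meet this connected set. By the standard theory of asymptotically constant operators \cite[Chapter 3]{KP}, for $\lambda\in\Sigma$ the operator $\LL-\lambda$ is Fredholm of index zero on $L^2$, and its null functions decay exponentially. A nonzero imaginary eigenvalue of $\LL$ would thus give one of $\LL^*=\partial_x^3+\e\partial_x^2+\ut\partial_x$. This is excluded by Proposition \ref{prop:imag}. Hence $\LL$ has no such eigenvalue on $L^2$ or on $L^2_b$.

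\step{2} For $\Omega=\cosh bx$,
\[
2\re\int\Omega\bar w\,\LL w=-\int(2\e\Omega+3\Omega')|w'|^2+\int(\Omega'''+\e\Omega''+\ut\Omega'-p\Omega)|w|^2 .
\]
Since $\ut\Omega'/\Omega\to-b$ at $\pm\infty$, there are $c_0,C>0$ and a bounded interval $K$ such that
\begin{equation}\label{gard}
\re(\LL w,w)_{L^2_b}\le-c_0\|w\|^2_{H^1_b}+C\|\mathbf 1_Kw\|_{L^2_b}^2 .
\end{equation}
For large $\lambda>0$, the map $\lambda-\LL\colon H^3_b\to L^2_b$ is invertible, because after conjugation by $\Omega^{1/2}$ it is a lower order perturbation of $\lambda+\partial_x^3$. The same is true for $\LL-C\mathbf 1_K$, which by \eqref{gard} then has no spectrum in $\re\lambda>-c_0$. As $\mathbf 1_K$ is relatively compact, the spectrum of $\LL$ in this half-plane consists of isolated eigenvalues of finite multiplicity.

If $(\lambda-\LL)w=F$ and $\re\lambda\ge-c_0$, then \eqref{gard} and the equation give
\[
\|w\|_{H^1_b}\le C\big(\|F\|_{H^{-1}_b}+\|w\|_{L^2_b}\big),\qquad|\lambda|\,\|w\|_{H^{-2}_b}\le C\big(\|F\|_{H^{-1}_b}+\|w\|_{H^1_b}\big).
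\]
Interpolating $L^2_b$ between $H^1_b$ and $H^{-2}_b$, we find $\Lambda$ such that
\begin{equation}\label{res}
\|w\|_{H^1_b}\le C\|F\|_{H^{-1}_b}\qquad\text{if }\re\lambda\ge-c_0,\ |\lambda|\ge\Lambda .
\end{equation}

\step{3} We have $p\in H^3_b$ and $\LL p=0$. If $w\in H^3_b$ and $\LL w=0$, then $w''-\e w'+\ut w=0$. The solutions of this equation that decay at $+\infty$ are the multiples of $p$. The equation $\LL w=p$ has no solution in $H^3_b$, since $\int\LL w=0$ and $\int p=-2$. So $0$ is algebraically simple.

\step{4} Let $N(\e)$ be the total multiplicity of the eigenvalues on $L^2_b$ with $\re\lambda>0$. They lie in $|\lambda|<\Lambda$. The map $\e\mapsto\LL$ is norm continuous into the bounded operators $H^3_b\to L^2_b$, so isolated eigenvalues, counted with multiplicity, vary continuously \cite[Chapter IV]{Kato}. By Steps 1 and 3, the only eigenvalue on the imaginary axis is $0$, which is simple for every $\e$. Hence $N$ is constant.

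Finally, let $\e=2$ and $\LL w=\lambda w$, with $\lambda\neq0$ and $0\ne w\in H^3_b$. Then $\int w=0$, so $V=\int_{-\infty}^xw$ belongs to $H^4$. As in \cite{Pego},
\[
\re\lambda\int|V|^2=-\e\int|V'|^2+\frac12\int p|V|^2<0 .
\]
Thus $N\equiv0$. With Step 2, this proves the assertion on $L^2_b$. By Step 1, a point of the $L^2$ spectrum in $\Sigma$ would be an eigenvalue on $L^2_b$ for small $b$. So there is none. \qed

\section{Proof of Theorem \ref{thm:main}: Nonlinear Stability}
Fix $\e,M>0$ and a small $b>0$. In particular, we require $|\ut\pm1|+|p|\le Ce^{-2b|x|}$ for $\pm x\ge-1$. Constants depend only on $\e$ and $M$.

\subsection{Linear Estimate with the Shift}
Put $\LL_Mw=\LL w-M\big(\int wp\big)p$.

\begin{lemma}\label{lem:lin}
There is $\gamma_0>0$ such that the solution of $r_t=\LL_Mr+F$, $r(0)=0$, satisfies, for all $T>0$ and $0\le\gamma\le\gamma_0$,
\[
\|r(T)\|_{L^2_b}^2+\int_0^Te^{-2\gamma(T-t)}\|r\|_{H^1_b}^2dt\le C\int_0^Te^{-2\gamma(T-t)}\|F\|_{H^{-1}_b}^2dt .
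\]
\end{lemma}

\begin{proof}
The added term has rank one. So the spectrum of $\LL_M$ in $\re\lambda>-c_0$ is discrete, and \eqref{res} holds for $\LL_M$ with the same proof.

Suppose that $\LL_Mw=\lambda w$ with $\re\lambda\ge0$. If $\lambda\ne0$, then $w+\frac M\lambda(\int wp)p$ is annihilated by $\LL-\lambda$, so it vanishes by Theorem \ref{thm:spec}. If $\lambda=0$, integration gives $\int wp=0$, and then $\LL w=0$. In both cases $w$ is a multiple of $p$. Since $\LL_Mp=-M\|p\|_{L^2}^2\,p$, we get $w=0$.

By \eqref{res} and the resolvent identity, $(\lambda-\LL_M)^{-1}\colon H^{-1}_b\to H^1_b$ is therefore analytic and bounded on some half-plane $\re\lambda\ge-\gamma_0$. Extend $F$ by zero for $t>T$ and take Laplace transforms. The Paley--Wiener theorem bounds the integral on the left. The energy estimate for $e^{\gamma t}r$ given by \eqref{gard} then bounds $\|r(T)\|_{L^2_b}$.
\end{proof}

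\subsection{Amplitude Bound without the Shock}
Let $g$ solve
\[
g_t+gg_x=\e g_{xx}-g_{xxx},\qquad g(0)=w_0,
\]
and write $\alpha=\|w_0\|_\ul$. By parabolic smoothing, $g$ is smooth with values in every $H^k$ for $t>0$. It satisfies
\begin{equation}\label{gL2}
\|g(T)\|_{L^2}^2+2\e\int_0^T\|g_x\|_{L^2}^2dt=\|w_0\|_{L^2}^2 .
\end{equation}
We use two elementary facts. First, let $\omega>0$ with $|\omega'|\le\omega$. Sobolev's inequality on unit intervals gives
\begin{equation}\label{ul}
\int\omega|B|^kh^2\le C\|B\|_\ul^k\int\omega(h^2+h_x^2),\qquad k=1,2 .
\end{equation}
Second, if $\|g(t_0)\|_\ul$ is small, then
\begin{multline}\label{short}
\sup_{[t_0,t_0+1]}\|g\|_\ul+\sup_y\|g_x\|_{L^2((t_0,t_0+1)\times(y,y+1))}\\
+\|g(t_0+1)\|_{W^{1,\infty}}\le C\|g(t_0)\|_\ul .
\end{multline}
This is proved in Appendix \ref{app}.

\begin{proposition}\label{prop:amp}
If $\alpha$ is small, then $\sup_{t\ge0}\|g(t)\|_\ul\le C\alpha$.
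\end{proposition}

\begin{proof}
Suppose that $\|g\|_\ul\le N$ on $[0,T]$, with $N$ small. By \eqref{short}, $|g|+|g_x|\le CN$ on $[1,T]$ and $\|g(1)\|_{L^\infty}\le C\alpha$. For $L\ge1$ let $k_L(x)=(\pi L)^{-1}\sech(x/L)$.

\step{1} We claim that for $1\le t_1\le T$,
\begin{equation}\label{avg}
\|k_L*g(t_1)\|_{L^\infty}\le C\alpha+CN(L^{-1}+N).
\end{equation}
Fix $y\in\R$ and solve the backward problem
\[
\varrho_t+(g\varrho)_x+\e\varrho_{xx}=0\quad\text{on }[1,t_1],\qquad\varrho(t_1)=k_L(\cdot-y).
\]
Then $\varrho>0$ and $\int\varrho\,dx=1$. The quotient $\varrho/k_L(\cdot-y)$ solves a parabolic equation with smooth bounded coefficients and terminal value $1$. So it is bounded above and away from zero, and $q=\varrho_x/\varrho$ is bounded with all its derivatives. This justifies the integrations by parts below. Put
\[
\mathcal A=\int_1^{t_1}\!\!\int g_x^2\varrho,\qquad\mathcal B=\int_1^{t_1}\!\!\int(q_x^2+q^4)\varrho .
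\]
Using $\varrho_{xx}=(q_x+q^2)\varrho$, we compute
\begin{align}
\frac d{dt}\int g\varrho&=-\int g_x(q_x+q^2)\varrho,\label{d1}\\
\frac12\frac d{dt}\int g^2\varrho&=-\e\int g_x^2\varrho-\frac32\int g_x^2q\varrho-\int gg_x(q_x+q^2)\varrho,\label{d2}\\
\frac d{dt}\int q^2\varrho&=2\e\int q_x^2\varrho+2\int g_xq_x\varrho .\label{d3}
\end{align}
Since $\int q^4\varrho=-3\int q^2q_x\varrho$, we have $\int q^4\varrho\le9\int q_x^2\varrho$. As $|q(t_1)|\le1/L$, \eqref{d3} gives $\mathcal B\le C(L^{-2}+\mathcal A)$. By \eqref{d2} and H\"older's inequality,
\[
\mathcal A\le C\big(N^2+N^{1/2}\mathcal A^{3/4}\mathcal B^{1/4}+N\mathcal A^{1/2}\mathcal B^{1/2}\big),
\]
so $\mathcal A\le CN^2(1+\mathcal B)$. For small $N$ we get $\mathcal A\le CN^2$ and $\mathcal B\le C(L^{-2}+N^2)$. The time integral of the right side of \eqref{d1} is bounded by $\sqrt{2\mathcal A\mathcal B}$. This proves \eqref{avg}.

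\step{2} Let $K_t$ have Fourier transform $e^{(ik^3-\e k^2)t}$. The inequality $\|h\|_{L^1}^2\le C\|\hat h\|_{L^2}\|\hat h'\|_{L^2}$ gives
\[
\|\partial_x^iK_t\|_{L^1}\le Ct^{-i/2}(1+t^{-1/4}),\qquad i=0,1 .
\]
Hence $\|K_\tau-K_\tau*k_L\|_{L^1}\le CL\tau^{-1/2}$ for $\tau\ge1$. If $T\ge\tau+1$, Duhamel's formula on $[T-\tau,T]$ and \eqref{avg} yield
\[
\|g(T)\|_{L^\infty}\le C_1\alpha+C_1N\big(L^{-1}+L\tau^{-1/2}+N\tau^{1/2}\big),
\]
with $C_1$ independent of $L$, $\tau$ and $T$. Fix $L$ and then $\tau$ so that $C_1(L^{-1}+L\tau^{-1/2})\le\frac14$. For small $\alpha$, iterating \eqref{short} gives $\|g\|_\ul\le C_2\alpha$ on $[0,\tau+1]$. Take $N=4\max(C_1,C_2)\alpha$, with $\alpha$ so small that $C_1N\tau^{1/2}\le\frac14$. Then the bound $N$ on $[0,T]$ implies $\|g(T)\|_\ul\le\frac34N$. By continuity, it holds for all time.
\end{proof}

We also need a monotonicity formula of the kind used for KdV in \cite{MM}. For a bounded smooth weight $\Omega=\Omega(x-Y(t))$,
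\[
\frac d{dt}\int\Omega g^2+\int(2\e\Omega+3\Omega')g_x^2=\int(\Omega'''+\e\Omega''-\dot Y\Omega')g^2+\frac23\int\Omega'g^3 .
\]
Take $\Omega_\pm=1\pm\tanh bx$, for which $|\Omega_\pm'|\le2b\,\Omega_\pm$ and $|\Omega_\pm''|+|\Omega_\pm'''|\le Cb|\Omega_\pm'|$. We estimate the cubic term by \eqref{ul} and Proposition \ref{prop:amp}. For $b$ and $\alpha$ small, this gives
\begin{equation}\label{mono}
\frac d{dt}\int\Omega_\pm g^2+\frac18\int|\Omega_\pm'|(g^2+g_x^2)\le0\qquad\text{whenever }\pm\dot Y\ge\frac14 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
We may assume $0<\alpha\le\alpha_0$. The right side of the equation for $X$ in \eqref{shift} is continuous in $t$, and it is bounded and Lipschitz in $X$ on bounded time intervals. So $X\in C^1([0,\infty))$, and
\begin{equation}\label{weq}
w_t=\LL_Mw+\dot Xw_x-ww_x .
\end{equation}

\step{1} We decompose $w$. Choose smooth $0\le\varphi_\pm\le1$ with $\varphi_++\varphi_-=1$ and $\varphi_\pm=1$ for $\pm x\ge1$. Set
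\begin{gather*}
g^\pm(t,x)=g(t,x+X(t)\pm t),\qquad\bar g=\varphi_+g^++\varphi_-g^-,\qquad r=w-\bar g,\\
D(t)=\sum_\pm\int\sech^2(bx)\big((g^\pm)^2+(g^\pm_x)^2\big)dx .
\end{gather*}
Then $r(0)=0$ and
\begin{equation}\label{req}
r_t=\LL_Mr+(Br)_x+F,\qquad B=\dot X-\bar g-\tfrac12r,
\end{equation}
where
\begin{align*}
F={}&\sum_\pm\Big(\big[-\partial_x^3+\e\partial_x^2+(\dot X\pm1)\partial_x,\ \varphi_\pm\big]g^\pm-\big((\ut\pm1)\varphi_\pm g^\pm\big)_x\Big)\\
&+\Big(\sum_\pm\varphi_\pm g^\pm g_x^\pm-\bar g\bar g_x\Big)-M\Big(\int\bar gp\Big)p .
\end{align*}
The commutators have order two and coefficients supported in $[-1,1]$. The quadratic term is supported in $[-1,1]$, and its $L^1$ norm is at most $C\|g\|_\ul D^{1/2}$. The functions $(\ut\pm1)\varphi_\pm$ and $p$ are $O(e^{-2b|x|})$. Together with \eqref{ul}, this gives
\begin{equation}\label{F}
\|F\|_{H^{-1}_b}^2\le C(1+\dot X^2)D,\qquad\|(Br)_x\|_{H^{-1}_b}\le C\|B\|_\ul\|r\|_{H^1_b}.
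\end{equation}
The coefficient $B$ is bounded on each strip $[0,T]\times\R$. So the energy estimate for \eqref{req}, with bounded approximations of the weight $\cosh bx$, shows that $r\in C([0,T];L^2_b)\cap L^2(0,T;H^1_b)$.

\step{2} We estimate $r$. Suppose that $\|r\|_{L^2_b}\le\sqrt\alpha$ on $[0,T]$. By Proposition \ref{prop:amp}, $|\dot X|+\|B\|_\ul\le C\sqrt\alpha$ there. For small $\alpha_0$ we thus have $|\dot X|\le\frac12$, and the term $(Br)_x$ can be absorbed in Lemma \ref{lem:lin}. For $0\le\gamma\le\gamma_0$ we obtain
\begin{equation}\label{rD}
\|r(T)\|_{L^2_b}^2+\int_0^Te^{-2\gamma(T-t)}\|r\|_{H^1_b}^2dt\le C\int_0^Te^{-2\gamma(T-t)}D\,dt .
\end{equation}
By Proposition \ref{prop:amp} and \eqref{short}, the integral of $D$ over any subinterval of $[0,T]$ of length at most one is bounded by $C\alpha^2$. Taking $\gamma=\gamma_0$, we get $\|r(T)\|_{L^2_b}\le C\alpha\le\frac12\sqrt\alpha$. By continuity, \eqref{rD} and $|\dot X|\le\frac12$ hold for all times.

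\step{3} We prove \eqref{est}. By \eqref{mono} with $Y=X\pm t$, and by \eqref{rD} with $\gamma=0$,
\[
\sup_t\|r\|_{L^2_b}^2+\int_0^\infty\big(\|r\|_{H^1_b}^2+D\big)dt\le C\|w_0\|_{L^2}^2 .
\]
Moreover,
\begin{gather*}
\|\bar g\|_{L^2}\le2\|g\|_{L^2},\qquad\|\bar g_x\|_{L^2}^2\le C\big(\|g_x\|_{L^2}^2+D\big),\\
\dot X^2+\|pw\|_{L^2}^2\le C\big(D+\|r\|_{L^2_b}^2\big).
\end{gather*}
With \eqref{gL2}, these bounds give \eqref{est}.

\step{4} We prove \eqref{decay}. Since $D\in L^1(0,\infty)$, \eqref{rD} with $\gamma=\gamma_0$ shows that $\|r(t)\|_{L^2_b}\to0$. The function $\bar g(t)$ involves $g(t,x)$ only for $|x|\ge t/2-1$. Applying \eqref{mono} with $Y=\pm(y+t/4)$, we get for every $y>0$
\[
\limsup_{t\to\infty}\|\bar g(t)\|_{L^2}^2\le C\sum_\pm\int\Omega_\pm(x\mp y)\,w_0^2\,dx .
\]
The right side tends to zero as $y\to\infty$. Hence $\|w(t)\|_{L^2}\to0$ and $\dot X(t)\to0$.

Finally, multiplying \eqref{weq} by $-w_{xx}$ gives
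\[
\frac d{dt}\|w_x\|_{L^2}^2\le C\big(\dot X^2+\|pw\|_{L^2}^2+\|w_x\|_{L^2}^2+\|w\|_{L^2}\|w_x\|_{L^2}^3\big).
\]
By Step 3, the right side is at most $h(t)(1+\|w_x\|_{L^2}^2)$ with $h\in L^1(0,\infty)$. So $\|w_x\|_{L^2}$ is bounded, and $\|w\|_{L^\infty}^2\le\|w\|_{L^2}\|w_x\|_{L^2}\to0$. Interpolation gives the remaining values of $q$. \qed

\section{Proof of Theorem \ref{thm:limit}: Zero Viscosity-Dispersion Limits}
The coefficients $(\nu\e,\nu^2\delta)$ give the same $\kappa$ for every $\nu$, and the corresponding shock is $\ut(\cdot/\nu)$. The initial perturbation $\phi_\nu*(u^0-\bar u)$ lies in $H^1$ and is bounded by $\alpha_0s$. Its squared $L^2$ norm is at most $\mathcal E_0$. So Theorem \ref{thm:main} applies with constants independent of $\nu$. Since $\|\ut(\cdot/\nu)-\bar u\|_{L^2}=\sqrt\nu\,\|\ut-\bar u\|_{L^2}$, it gives \eqref{limit}. It also gives
\[
s\,|X_\nu(t)-X_\nu(t')|^2\le C\mathcal E_0|t-t'|,\qquad X_\nu(0)=0 .
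\]
By the Arzel\`a--Ascoli theorem, $X_\nu\to X_\infty$ locally uniformly along a sequence. Then $\bar u(\cdot-\sigma t-X_\nu)\to\bar u(\cdot-\sigma t-X_\infty)$ in $L^2_{loc}$. By \eqref{limit}, $u^\nu-\bar u(\cdot-\sigma t-X_\nu)$ converges weakly-$*$ in $L^\infty(0,\infty;L^2)$ along a further subsequence. The bound on $u_\infty$ follows from lower semicontinuity of the norm. \qed

\appendix
\section{Proof of \eqref{short}}\label{app}
We may take $t_0=0$. Let $\omega=\sech(b(x-y))$ and $h=\partial_x^kg$, with $k=0,1,2$. Then $h_t+h_{xxx}-\e h_{xx}=-\frac12\partial_x^{k+1}(g^2)$. Since $b$ is small, multiplication by $\omega h$ gives, uniformly in $y$,
\[
\frac d{dt}\int\omega h^2+\e\int\omega h_x^2\le C\int\omega h^2+C\int\omega\,|\partial_x^k(g^2)|^2 .
\]
By \eqref{ul}, the last term is at most $C\|g\|_\ul^2\int\omega(h^2+h_x^2)$ for $k=0,1$. For $k=2$ there is the additional term $C\|g_x\|_\ul^2\int\omega(g_x^2+g_{xx}^2)$. Note also that $\sup_y\int\omega h^2$ is comparable to $\|h\|_\ul^2$.

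For $k=0$, Gronwall's inequality and a continuity argument bound the first two terms of \eqref{short}. For $k=1$, multiply by $t$ and integrate. This bounds $\sup_{[1/2,1]}\|g_x\|_\ul^2$ and $\int_{1/2}^1\int\omega g_{xx}^2$ by $C\|g(0)\|_\ul^2$. For $k=2$, multiply by $t-\frac12$ and integrate over $[\frac12,1]$ to get $\|g_{xx}(1)\|_\ul\le C\|g(0)\|_\ul$. Sobolev's inequality now bounds $\|g(1)\|_{W^{1,\infty}}$. \qed

\end{document}
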